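\documentclass[11pt,oneside]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{hypo}[thm]{Hypothesis}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\GG}{\mathbb G^N}
\newcommand{\x}{\mathsf x}
\newcommand{\ff}{\mathbf f}
\newcommand{\uu}{\mathbf u}
\newcommand{\bV}{\mathbf V}
\newcommand{\bW}{\mathbf W}
\newcommand{\bR}{\mathbf R}
\newcommand{\D}{\mathsf D}
\newcommand{\sC}{\mathsf C}
\newcommand{\sB}{\mathsf B}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fo}{\mathfrak f}
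\newcommand{\fm}{\mathfrak m}
\newcommand{\msc}{\mu_{\rm sc}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Transport maps for polynomials in GUE matrices]{Transport maps for polynomials in GUE matrices and universality of the whole spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the spectrum of a generic self-adjoint polynomial in independent GUE matrices is a smooth deformation of the spectrum of a single GUE matrix. More precisely, we build an explicit map, with regularity bounds independent of the dimension $N$, which sends the law of the GUE eigenvalues to the joint law of all $N$ eigenvalues of the polynomial, with an error $N^{-c}$ in total variation. The assumption on the polynomial is algebraic and involves no small parameter; it covers for example $X_1X_2+X_2X_1$. The spectrum is therefore asymptotically a log-gas, and after unfolding it is contiguous to the GUE. Universality of the gaps, of the extreme gaps and of both edges follows at once.
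\end{abstract}
\maketitle

\section{Introduction.}

Given a self-adjoint element $p$ of the algebra $\cP=\C\langle\x_1,\dots,\x_d\rangle$ of non-commutative polynomials, we study the random matrix
\[
H:=p(X_1,\dots,X_d),
\]
where $X=(X_1,\dots,X_d)$ is a tuple of $N\times N$ Hermitian matrices with law $\PP\propto e^{-\frac N2\sum_i\Tr X_i^2}dX$. Let $\PP^N_p$ be the law of its eigenvalues $\lambda_1\le\dots\le\lambda_N$. For $p=\x_1$ this is the GUE law
\[
\GG(dx)\propto \mathbf 1_{x_1<\dots<x_N}\prod_{a<b}(x_b-x_a)^2\,e^{-\frac N2\sum_a x_a^2}\,dx ,
\]
but for a general $p$ there is no formula for $\PP_p^N$. The spectral measure of $H$ converges to the law $\mu$ of $h:=p(s_1,\dots,s_d)$, where the $s_i$ are free semicircular variables \cite{Vo}, and there are no outliers \cite{HT}.

Bekerman, Figalli and Guionnet \cite{BFG} proved that any two non-critical one-cut $\beta$-models with the same $\beta$ are related, up to a small error in total variation, by a map which at first order acts on each eigenvalue separately. This is a very strong form of universality, since it concerns all the eigenvalues simultaneously. They also pointed to non-commutative functions of several GUE matrices as a case in which almost nothing was known about local statistics. Our purpose is to construct such a map between $\GG$ and $\PP^N_p$ for generic $p$.

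\medskip
For polynomials of the form $\x_1+\epsilon q$ with $\epsilon$ small, approximate transport maps were found by Figalli and Guionnet \cite{FG}. Their construction is a convergent expansion in $\epsilon$. The transport maps between tuples of matrices built in \cite{GS,JNP} are themselves non-commutative functions, so they do not describe individual eigenvalues.

Far from linear polynomials, local laws were obtained in \cite{An} for the anticommutator, in \cite{EKN} under stability assumptions, and in \cite{FKN} at the edges of quadratic polynomials. The best result on local statistics is due to Guionnet, Huang and Wang \cite{GHW}. Using the characterization of the sine process by its loop equations \cite{BH}, they show that a non-composite polynomial in Wigner matrices has sine statistics at all but finitely many bulk energies. That theorem allows more polynomials and more general entries than we do. It describes a bounded number of eigenvalues near a fixed energy, and it leaves open the edges and the exceptional energies. Here we identify the joint law of all $N$ eigenvalues.

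\medskip
Unlike in \cite{BFG,Sh}, we have no density to start from, and most of the work consists in finding it. We first show that $X\mapsto p(X)$ is a submersion at typical points, with bounds that are almost independent of $N$. Integration by parts then expresses all derivatives of the density of $H$ as conditional expectations. By unitary invariance, the derivative along a cycle of off-diagonal entries is a divided difference of the forces acting on the eigenvalues. We bound these derivatives and find that the force on an eigenvalue, apart from the usual repulsion, is a smooth function of its position up to a negligible error. Consequently $\PP^N_p$ differs from a log-gas only through the law of a few smooth linear statistics. These are Gaussian, and a flow of the kind introduced in \cite{BFG} adjusts their covariance. No local law for $H$ below the scale $N^{-1/100}$ is used.

\medskip
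To state the results, call $q\in\cP$ \emph{irreducible} if it is not a product of two non-constant elements of $\cP$.

\begin{hypo}\label{hyp}
The polynomial $p-E$ is irreducible for every $E\in\R$, and the function that $p$ defines on $\R^d$ is not constant.
\end{hypo}

\begin{rem}
The first condition holds whenever the homogeneous part of $p$ of top degree is irreducible. For $d\ge2$ the hypothesis is therefore satisfied on an open dense set of self-adjoint polynomials of any given degree. Examples are $\x_1\x_2+\x_2\x_1$, $\x_1\x_2\x_1+\x_2\x_1\x_2$ and $\x_1^n+\x_2^n$, plus arbitrary self-adjoint terms of lower degree. Neither condition can simply be dropped. For $\x_1^2$ the spectrum has a hard edge. For $i(\x_1\x_2-\x_2\x_1)$ the law $\PP_p^N$ is carried by the hyperplane $\sum\lambda_a=0$.
\end{rem}

Under Hypothesis \ref{hyp} we shall see that $\mu$ is one-cut and non-critical in the sense of \cite{BFG}. Its support is an interval $I=[E_-,E_+]$, and its density is $\sqrt{(E-E_-)(E_+-E)}$ times a positive analytic function on $I$. Hence the increasing map $T_0:[-2,2]\to I$ that sends the semicircle law $\msc$ to $\mu$ is an analytic diffeomorphism. We extend it to a smooth diffeomorphism of $\R$, affine near $\pm\infty$. For $x\in\R^N$ put $M_N:=\sum_a\delta_{x_a}-N\msc$.

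\begin{thm}\label{thm:T}
Assume Hypothesis \ref{hyp}. There are constants $c,C>0$ and $c_0\in\R$, and functions $\mathbf z,\mathbf k\in C_c^\infty(\R^2)$, all independent of $N$, with the following properties.
\begin{enumerate}
\item Let $F^N_t$ be the flow on $\R^N$ of $\dot x_a=\frac1N\int\mathbf z(x_a,y)\,dM_N(y)$, and let $T^N:=T_0^{\otimes N}\circ F_1^N$. Then
\[
\big\|T^N_\#\GG-\PP^N_p\big\|_{TV}\le CN^{-c}.
\]
\item There are sets $\mathcal E_N\subset\R^N$ with $\GG(\mathcal E_N)\ge1-CN^{-c}$ such that the law of $(T_0^{-1}(\lambda_a))_{a\le N}$ is within $CN^{-c}$ in total variation of
\[
\mathbf 1_{\mathcal E_N}\exp\Big(c_0-\frac12\iint\mathbf k(x,y)\,dM_N(x)\,dM_N(y)\Big)\,d\GG .
\]
In particular this law and $\GG$ are mutually contiguous.
\end{enumerate}
\end{thm}

The functions $\mathbf z$ and $\mathbf k$ are computed from a determinant of fixed size; see \eqref{eq:cov} and \eqref{eq:zk}. Universality takes the following form.

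\begin{thm}\label{thm:univ}
Assume Hypothesis \ref{hyp}. One can couple $\lambda\sim\PP_p^N$ and $x\sim\GG$ so that, with probability at least $1-CN^{-c}$,
\[
\lambda_a=T_0(x_a)+\frac1N\,T_1^N(x_a)\qquad\text{for all }a=1,\dots,N .
\]
Here $T_1^N:\R\to\R$ is a random function, and all moments of all its $C^k$ norms are bounded uniformly in $N$. Moreover:
\begin{enumerate}
\item For each $\eps>0$, with probability tending to one, all the gaps satisfy
\[
\max_{a<N}\Big|\frac{T_0^{-1}(\lambda_{a+1})-T_0^{-1}(\lambda_a)}{x_{a+1}-x_a}-1\Big|\le N^{-1+\eps}.
\]
\item For each $k$, the vector $\big(N^{2/3}(\lambda_{N+1-j}-E_+)/T_0'(2)\big)_{j\le k}$ converges in law to the $k$ largest points of the Airy process. The analogous statement holds at $E_-$.
\item $\frac1{\log N}\sup_E\big|\#\{a:\lambda_a\le E\}-N\mu((-\infty,E])\big|$ converges to $1/\pi$ in probability.
\end{enumerate}
\end{thm}

Part (1) gives the GUE gap distribution everywhere in the bulk, with no exceptional energy. It also transfers the limit theorems of \cite{BB} on the smallest and largest gaps to the unfolded spectrum.

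\medskip
Sections \ref{sec:free} and \ref{sec:loc} deal with the operator $h$. In Section \ref{sec:inv} we invert the differential of $p$, and in Section \ref{sec:force} we estimate the force on an eigenvalue. Theorem \ref{thm:T} is proved in Section \ref{sec:flow} and Theorem \ref{thm:univ} in Section \ref{sec:univ}.

Hypothesis \ref{hyp} is in force throughout. We write $\tr=N^{-1}\Tr$ on $N\times N$ matrices, and $\tau$ for the trace on $\cA:=C^*(s_1,\dots,s_d)$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(N^{-D})$ for every $D$. In exponents such as $N^{C\eps}$ or $N^{C\eta}$, the constant $C$ does not depend on $\eps$ or $\eta$, and $N$ is large.

\section{Solving the limiting problem}\label{sec:free}

The link between irreducibility and Perron--Frobenius theory that we use in this section also underlies \cite[Section 3]{GHW}. The normalizations and the cubic expansion in the proof of Proposition \ref{prop:G} follow ideas of \cite{AEK}. We need conclusions valid at every energy, so we give full proofs.

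\subsection{Linearizing $p$}
Write $p=p_{\le1}+\sum_{i,j}\x_iq_{ij}\x_j$ with $p_{\le 1}$ affine. The self-adjoint matrix polynomial $q=(q_{ij})$ has a minimal self-adjoint realization $q=-\Lambda^*Q^{-1}\Lambda$, where $\Lambda$ is a constant matrix and $Q=Q_0+\sum Q_i\x_i$ has Hermitian coefficients with $Q_0$ invertible (see \cite[Section 4]{HMV}). Minimality means that the rows of $Q^{-1}\Lambda$ are linearly independent over $\C$. It implies that every product of more than $\deg q$ of the matrices $Q_0^{-1}Q_i$ vanishes, so $Q^{-1}$ is a polynomial of degree at most $\deg p-2$. With $\x$ the column of the variables, set
\[
L(z):=\begin{pmatrix}p_{\le1}-z&(\Lambda\x)^*\\ \Lambda\x&Q\end{pmatrix}=K_0-zJ+\sum_{i=1}^dK_i\x_i,\qquad
\ff:=\begin{pmatrix}1\\-Q^{-1}\Lambda\x\end{pmatrix}.
\]
The $K_i$ are Hermitian $m\times m$ matrices and $J=e_1e_1^*$. The entries $f_1,\dots,f_m$ of $\ff$ are linearly independent and have degree less than $\deg p$. Schur's formula gives
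\begin{equation}\label{eq:schur}
L(z)\ff=(p-z)e_1,\qquad L(z)^{-1}=\ff\,(p-z)^{-1}\ff^*+0\oplus Q^{-1}.
\end{equation}
Differentiating $p-z=\ff^*L(z)\ff$, we obtain the differential $\D$ of $p$ and its adjoint:
\begin{equation}\label{eq:D}
\D[Z_1,\dots,Z_d]=\sum_{i,j,k}(K_i)_{jk}f_j^*Z_if_k,\qquad(\D^*B)_i=\sum_{j,k}(K_i)_{jk}f_kBf_j^* .
\end{equation}

\begin{lem}\label{lem:pencil}
Let $E\in\R$ and $\mathcal K_E:=\{K_0-EJ,K_1,\dots,K_d\}$.
\begin{enumerate}
\item If $0\ne R\ne\C^m$ is a subspace, then $\dim\sum_{K\in\mathcal K_E}KR>\dim R$.
\item If $Z'K=KZ$ for all $K\in\mathcal K_E$, then $Z$ is scalar.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Otherwise $\mathcal K_E$ maps $R$ into a space $R'$ of the same dimension. In suitable bases $L(E)$ is then block triangular, with square diagonal blocks $L_1:R\to R'$ and $L_2$. Up to invertible factors over $\cP$, the matrix $L(E)$ equals both $(1\oplus L_2)U(L_1\oplus1)$, with $U$ invertible, and $(p-E)\oplus1_{m-1}$. Over $\cP$, a matrix stably associated to an irreducible polynomial is not a product of two non-invertible square matrices \cite[Chapter 3]{Co}. So $L_1$ or $L_2$ is invertible over $\cP$. Taking adjoints if necessary, we may assume it is $L_1$.

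For $0\ne r\in R'$ there is then $y\in\cP^m$ with $L(E)y=r$. Multiplying by $\ff^*$ gives $(p-E)y_1=\ff^*r$. This is impossible, because $\ff^*r$ is non-zero and has degree less than $\deg p$.

(2) Let $c$ be an eigenvalue of $Z$ and suppose $Z\ne c$. The family $\mathcal K_E$ maps the kernel and the range of $Z-c$ into those of $Z'-c$. By (1) both dimensions increase strictly, which is absurd.
\end{proof}

\subsection{Regularity of the Dyson equation}
From now on $L(z)$ is evaluated at $s$. Put
\[
G(z):=(\mathrm{id}\otimes\tau)\,L(z)^{-1},\qquad S[B]:=\sum_{i=1}^dK_iBK_i,\qquad W_i:=-GK_i,
\]
and $W_w:=W_{w_1}\cdots W_{w_n}$ for a word $w=w_1\dots w_n$. By \eqref{eq:schur}, $G_{11}(z)=\int(E-z)^{-1}d\mu(E)$. Since the $f_j$ are linearly independent, $\Im G>0$ when $\Im z>0$, and $G'>0$ at real points outside the spectrum. The Dyson equation \cite{Le,HT} and two of its consequences read
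\begin{gather}
G^{-1}+S[G]=K_0-zJ,\label{eq:mde}\\
GL(z)=1+\sum_iW_i^2-\sum_iW_i\x_i,\qquad \Im G=G\big(J\Im z+S[\Im G]\big)G^*.\label{eq:mde2}
\end{gather}
The last identity also holds with the outer factors $G$ and $G^*$ exchanged. Differentiating \eqref{eq:mde}, multiplying by $G$ and taking the trace, we get $(\log\det G-\frac12\Tr GS[G])'=G_{11}$. Thus, for a real constant $c_1\ne0$,
\begin{equation}\label{eq:det}
\det G(z)=c_1\exp\Big(\frac12\Tr GS[G]-\int\log(z-E)\,d\mu(E)\Big).
\end{equation}

A tuple of matrices is \emph{irreducible} if it has no common non-trivial invariant subspace. We use two facts about irreducible tuples $W,W'$.

(PF1) The spectral radius of $B\mapsto\sum W_iBW_i^*$ is an algebraically simple eigenvalue, with a positive definite eigenvector \cite{EH}.

(PF2) If this radius is $1$ for both $W$ and $W'$, then $B\mapsto\sum W_iBW_i'^*$ has spectral radius at most $1$, and it has a non-zero fixed point only if $W$ and $W'$ are similar.

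To see (PF2), apply similarities so that $\sum W_iW_i^*=\sum W_i'W_i'^*=1$. The map is then a contraction. If $B$ is a fixed point of norm one, the space $\{v:|Bv|=|v|\}$ is invariant under the $W_i'^*$. Hence $B$ is unitary, and $W_i^*B=BW_i'^*$.

\begin{prop}\label{prop:G}
The spectrum of $h$ is an interval $I=[E_-,E_+]$, and $\mu$ is non-critical. Write
\[
z(\zeta):=\tfrac12(E_++E_-)+\tfrac14(E_+-E_-)(\zeta+\zeta^{-1}),\qquad|\zeta|<1 .
\]
\begin{enumerate}
\item As a function of $\zeta$, the matrix $G$ is analytic near the closed unit disc and invertible for $0<|\zeta|\le1$. For $|\zeta|=1$ the tuple $W(\zeta)$ is irreducible.
\item The matrices $\rho(E):=\Im G(E+i0)/\Im G_{11}(E+i0)$ and $\sigma:=S[\rho]$ extend analytically to $I$ and are positive definite there. With $G=G(E+i0)$ one has $G\sigma G^*=G^*\sigma G=\rho$. At $E_\pm$ the matrix $G$ is Hermitian and $\varkappa:=\Tr\big((G^{-1}\rho)^3\big)\ne0$.
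\item The algebra $\mathcal T$ generated by the functions $\Tr W_w$ contains $\det G$ and $z\det G$, and separates the points of the closed disc.
\item Let $\Phi_{\zeta,\omega}(B):=G(\zeta)S[B]G(\omega)$ and $\cD(\zeta,\omega):=\det(1-\Phi_{\zeta,\omega})$. Near the torus $|\zeta|=|\omega|=1$, the function $\cD(\zeta,\omega)/(1-\zeta\omega)$ is analytic and does not vanish.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: $G$ is bounded on bounded subsets of the upper half-plane.}
Since $\Im G>0$, we can write $G=AUA^*$ with $U$ diagonal and unitary and $\Im U>0$. Let $\tilde S$ be defined like $S$ from $\tilde K_i=A^*K_iA$. Then $U^*+\tilde S[U]=A^*(K_0-zJ)A$, and the imaginary part gives $\tilde S[\Im U]\le\Im U$. The map $\tilde S$ preserves positivity and is self-adjoint, so its norm on Hilbert--Schmidt matrices is at most $1$. In particular $\sum\Tr\tilde K_i^2=\Tr\tilde S[1]\le m$. So $A^*KA$ is bounded for $K\in\mathcal K_{\Re z}$, and $\Tr GS[G]=\Tr U\tilde S[U]$ is bounded. By \eqref{eq:det}, $|\det A|\ge c$.

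If $m=1$ we are done. Otherwise let $a_1\ge\dots\ge a_m$ be the singular values of $A$. In the basis of its left singular vectors, $|K_{jk}|\le C/(a_ja_k)$. If $a_ja_{m-j}$ were unbounded for some $1\le j<m$, then in the limit some $\mathcal K_E$ would have a common zero block of size $(m-j)\times j$, against Lemma \ref{lem:pencil}. So these products are bounded, and therefore so is $a_1\cdots a_{m-1}$. It follows that $a_m\ge c$, and then $a_1\le C/a_{m-1}\le C$. By \eqref{eq:mde}, $G^{-1}$ is bounded too. In particular $\mu$ has no atoms.

\emph{Step 2: the bulk.}
Let $G_0$ be a limit point of $G(z)$ as $z\to E\in\operatorname{supp}\mu$ from above. By \eqref{eq:mde2}, a subspace $R$ invariant under the $G_0K_i$ is mapped into $G_0^{-1}R$ by $\mathcal K_E$. Hence $(G_0K_i)_i$ is irreducible, and likewise $(G_0^*K_i)_i$. The map $\Phi_0(B)=G_0S[B]G_0^*$ has spectral radius at most $1$ and fixes $\Im G_0$. So either $\Im G_0>0$ or $\Im G_0=0$.

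Suppose $\Im G_0>0$. If $B\mapsto G_0S[B]G_0$ had a non-zero fixed point, (PF2) and \eqref{eq:mde2} would give $Z$ with $Z^{-1}G_0KZ=G_0^*K$ for all $K\in\mathcal K_E$. By Lemma \ref{lem:pencil}(2), $Z$ would be scalar, and then $(\Im G_0)K_i=0$ for all $i$, which is false. So the implicit function theorem applies to \eqref{eq:mde}. Thus $G$ continues analytically through $E$, and $\mu$ has a positive density near $E$.

Suppose $\Im G_0=0$. Then $\det G_0$ and $\Tr G_0S[G_0]$ are real, and \eqref{eq:det} shows that $\mu((E,\infty))$ is an integer. So $E$ is the minimum or the maximum of the support. Every other point of the support is interior, and the support is an interval.

\emph{Step 3: the edges.}
We treat $E_+$; the other edge is symmetric. As $z\downarrow E_+$ along the real axis, $G$ decreases to a Hermitian matrix $G_0$. If $1-\Phi_0$ were invertible, $G$ would be analytic and Hermitian near $E_+$, which is impossible. So by (PF1) the kernel of the self-adjoint map $\mathcal L(B)=G_0^{-1}BG_0^{-1}-S[B]$ is spanned by some $\rho>0$.

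After a congruence, which replaces $J$ by another non-zero matrix $J\ge0$, we may assume that $G_0=U$ is diagonal with $U^2=1$ and that $\rho$ is diagonal. Then $S[\rho]=\rho$, so $S$ is a Hilbert--Schmidt contraction. With $G=U+\Delta$, equation \eqref{eq:mde} becomes
\[
(z-E_+)J=\mathcal L\Delta-U\Delta U\Delta U+U\Delta U\Delta U\Delta U-\cdots .
\]
Since $\Tr\rho J>0$, its solutions near $(U,E_+)$ form an analytic curve
\[
\Delta=\theta\rho+\theta^2Y+\cdots,\qquad z-E_+=c_2\theta^2+c_3\theta^3+\cdots,
\]
with $Y$ Hermitian. Pairing with $\rho$ gives $c_2\Tr\rho J=-\varkappa$.

Assume $\varkappa=0$. Then $\mathcal LY=U\rho^2$, that is, $Y':=S[Y]=U(Y-U\rho^2)U$. At the next order,
\[
c_3\Tr\rho J=\Tr\rho^4-2\Tr U\rho^2Y=\|Y'\|_{HS}^2-\|Y\|_{HS}^2\le0 .
\]
On the other hand $z>E_+$ corresponds to $\Delta>0$, hence to $\theta>0$, so $c_3\ge0$. Therefore $\|S[Y]\|_{HS}=\|Y\|_{HS}$, which forces $S[Y']=Y$. Put $Z=Y\rho^{-1}$ and $Z'=Y'\rho^{-1}=UZU-U\rho$. Expanding the squares gives
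\[
\sum_{i=1}^d\|\rho^{1/2}(Z'K_i-K_iZ)\rho^{1/2}\|_{HS}^2=\Tr\rho Y\rho^{-1}Y-\Tr\rho Y'\rho^{-1}Y'.
\]
The same identity holds with $Y$ and $Y'$ exchanged, so both sides vanish and $Z'K_i=K_iZ$. For $K=K_0-E_+J=U+S[U]$ we then find
\[
Z'K-KZ=Z'U-UZ+S[ZU-UZ']=-\rho+S[\rho]=0 .
\]
By Lemma \ref{lem:pencil}(2), $Y$ is a multiple of $\rho$. This contradicts $\mathcal LY=U\rho^2$.

So $\varkappa\ne0$, and $G$ is analytic in $\sqrt{z-E_+}$, with derivative at the edge a non-zero multiple of $\rho$. This proves non-criticality, (1) and (2).

\emph{Step 4: separation.}
Evaluate \eqref{eq:mde2} at $t\in\R^d$. We see that $\mathcal T$ contains
\[
\det\Big(1+\sum W_i^2-\sum t_iW_i\Big)=\det Q_0\,(p(t)-z)\det G .
\]
Since $p(t)$ takes two different values, $\det G$ and $z\det G$ belong to $\mathcal T$. By \eqref{eq:det}, $\det G$ has a simple zero at $\zeta=0$. So these two functions separate all pairs of points, except possibly $\zeta\ne\bar\zeta$ on the circle. If such a pair were not separated by $\mathcal T$, then $\det G$ and $\Tr GS[G]=\sum\Tr W_i^2$ would be real at an interior point of $I$. We saw in Step 2 that this cannot happen.

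\emph{Step 5: the zeros of $\cD$.}
We have $\Phi_{\zeta,\omega}(B)=\sum W_i(\zeta)BW_i(\bar\omega)^*$. By (3) and (PF2), $\cD$ vanishes on the torus only where $\omega=\bar\zeta$. There $1$ is a simple eigenvalue, with eigenvector $\rho$ and left eigenvector $\ell=\Tr(\sigma\,\cdot)$. Continue this eigenvalue $\nu$, and $\ell$, analytically. Subtracting \eqref{eq:mde} at $\zeta$ and $\omega$ gives
\[
(1-\nu)\,\ell\Big(\frac{G(\zeta)-G(\omega)}{\zeta-\omega}\Big)=\frac{E_+-E_-}4\Big(1-\frac1{\zeta\omega}\Big)\ell\big(G(\zeta)JG(\omega)\big).
\]
At $\omega=\bar\zeta$ the difference quotient is a non-zero multiple of $\rho$, including when $\zeta=\pm1$, and $\ell(GJG^*)=\rho_{11}=1$. This proves (4).
\end{proof}

\section{Localizing in the spectrum of $h$}\label{sec:loc}

We realize $s_i=l_i+l_i^*$ on the full Fock space, where $l_i^*l_j=\delta_{ij}$. For a word $w$ let $l_w=l_{w_1}\cdots l_{w_n}$, and let $\tilde w$ be the reversed word. The Wick polynomials $U_w\in\cP$ satisfy $U_w(s)=\sum_{w=w'w''}l_{w'}l_{\tilde w''}^*$ and form an orthonormal basis of $L^2(\tau)$. Repeated semicircular integration by parts gives
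\begin{equation}\label{eq:wick}
(\mathrm{id}\otimes\tau)\big(U_w^*L(z)^{-1}\big)=W_w(z)G(z).
\end{equation}
Write $[g](E):=(g(E+i0)-g(E-i0))/2\pi i$. By \eqref{eq:wick}, the conditional expectation of $U_w^*$ given $h$ is the continuous function $[W_wG]_{11}/[G]_{11}$ of $h$. So for each $Y\in\cA$ there is $\bar Y\in C(I)$ with $\|\bar Y\|_\infty\le\|Y\|$ and $\tau(Y\phi(h))=\int\bar Y\phi\,d\mu$ for all $\phi$. By \eqref{eq:schur},
\begin{equation}\label{eq:frho}
\overline{f_j^*f_k}(E)=\rho_{kj}(E).
\end{equation}

\subsection{Compressing to a spectral window}

\begin{prop}\label{prop:eth}
Let $I'\subset I$ be an interval, $E\in I'$ and $P=\mathbf 1_{I'}(h)$. For every polynomial $Y$ in $s$ of degree at most $n$, where $n\ge1$,
\[
\|P(Y-\bar Y(E))P\|\le Cn^3\,\|Y\|\,\mu(I')^{1/2}.
\]
\end{prop}

\begin{proof}
Let $G=G(E+i0)$, $V=-\sum GK_il_i$ and $V'=-\sum G^*K_il_i$. By \eqref{eq:mde} and Proposition \ref{prop:G}(2),
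\begin{equation}\label{eq:fact}
L(E)=(1-V')^*G^{-1}(1-V),\qquad V^*\sigma V=V'^*\sigma V'=\sigma .
\end{equation}
Let $\delta=|I'|$, and let $\psi$ be a unit vector in the range of $P$. Set $u=\ff\psi$ and $b=\sigma^{-1}G^{-1}(1-V)u$. Then $(1-V')^*\sigma b=L(E)u=O(\delta)$. Since $V'$ is an isometry for the inner product given by $\sigma$,
\[
\|\sigma^{1/2}(1-V')b\|^2=2\Re\langle b,(1-V')^*\sigma b\rangle\le C\epsilon^2,\qquad\epsilon:=(\delta\|b\|)^{1/2}.
\]

We claim that $\epsilon^2\le C\mu(I')$. Suppose first that $E=E_\pm$. The Gram matrix of the components of $b$ is fixed by $B\mapsto GS[B]G$ up to $O(\epsilon\|b\|)$. So it equals $\|b\|^2\rho/\Tr\rho+O(\epsilon\|b\|)$, and
\[
\delta\ge|\langle u,L(E)u\rangle|=|\langle b,\sigma G\sigma b\rangle|\ge|\varkappa|\,\|b\|^2/\Tr\rho-C\delta^{1/2}\|b\|^{3/2}.
\]
Thus $\|b\|\le C\delta^{1/2}$. This argument used only $\|(h-E)\psi\|\le\delta$. If $E$ is at distance $\delta'$ from the nearest edge, apply it at that edge with $\delta+\delta'$ in place of $\delta$. As $G$ and $\sigma$ are $\frac12$-H\"older in $E$, we get $\|b\|\le C(\delta+\delta')^{1/2}$. The claim follows, because $\mu(I')\asymp\delta(\delta+\delta')^{1/2}$.

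Next, $u=Vu+G\sigma b=Vu-\sum\rho K_il_ib+O(\epsilon)$. Hence $\uu=(u,b)$ satisfies
\begin{equation}\label{eq:bV}
\uu=\bV\uu+O(\epsilon),\qquad\bV:=\sum_i\bW_il_i,\qquad\bW_i:=-\begin{pmatrix}GK_i&\rho K_i\\0&G^*K_i\end{pmatrix},
\end{equation}
and $\|\bV^k\|\le Ck$ for $k\ge1$. The Gram matrix $\bR$ of $\uu$ is therefore fixed up to $O(\epsilon)$ by $\boldsymbol\Phi:\bR\mapsto\sum\bW_i\bR\bW_i^*$.

The fixed space of $\boldsymbol\Phi$ has dimension two for every $E\in I$. In the interior, $\rho$ is a multiple of $G-G^*$. So a matrix $\big(\begin{smallmatrix}1&c\\0&1\end{smallmatrix}\big)$ with $c$ scalar conjugates $\bW$ to $W(E+i0)\oplus W(E-i0)$, whose fixed space is spanned by $\rho\oplus0$ and $0\oplus\rho$. At an edge the dimension is at least two by continuity. To bound it, write the equations for the four blocks of a fixed point, with $\Phi_0(B)=GS[B]G$. We have $R_{22}=\beta\rho$ and $(1-\Phi_0)R_{12}=\beta\rho\sigma G$. Pairing with $\sigma$ gives $\beta\varkappa=0$. Then $R_{12}=\alpha\rho$, $R_{21}=\alpha'\rho$ and $(1-\Phi_0)R_{11}=(\alpha+\alpha')\rho\sigma G$. So $\alpha+\alpha'=0$ and $R_{11}\in\C\rho$.

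Thus $1-\boldsymbol\Phi$ has constant rank on $I$. Its kernel is continuous in $E$, and there is an exact fixed point $\bR^0=\bR+O(\epsilon)$, uniformly in $E$.

Decompose $Y=\sum_{|j|\le n}Y_j$, where $Y_j$ collects the terms $l_vl_w^*$ with $|v|-|w|=j$. Averaging over the automorphisms $l_i\mapsto e^{it}l_i$ shows that $\|Y_j\|\le\|Y\|$. Let $\mathbf J$ be the projection on the first coordinate of $\C^{2m}$. The operator $y_j=\bV^{*(n+j)}\mathbf JY_j\bV^n$ is a scalar $2m\times2m$ matrix of norm at most $Cn^2\|Y\|$. Since $\|\uu-\bV^k\uu\|\le Ck^2\epsilon$ and $\|\bV^k\uu\|\le C+Ck^2\epsilon$, and since we may assume $n^2\epsilon\le1$,
\[
\langle\psi,Y\psi\rangle=\sum_j\Tr(y_j\bR^0)+O(n^3\epsilon\|Y\|).
\]
The sum on the right is the value at $Y$ of the functional $l_vl_w^*\mapsto(\bW_w\bR^0\bW_v^*)_{11}$. In the interior of $I$ this functional is a combination of the two functionals $l_vl_w^*\mapsto(W_w\rho W_v^*)_{11}$, with $W$ taken at $E\pm i0$. On $U_w^*$ each of them gives a telescoping sum:
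\[
\sum_{w=w'w''}(W_{w'}\rho W_{\tilde w''}^*)_{11}=[W_wG]_{11}/[G]_{11}.
\]
So $\sum_j\Tr(y_j\bR^0)=\bR^0_{11}\bar Y(E)$, and by continuity this also holds at the edges. Finally $\bR_{11}^0=1+O(\epsilon)$. We have bounded the numerical radius of $P(Y-\bar Y(E))P$, and hence its norm.
\end{proof}

Fix a smooth even function $\kappa:\R\to[0,1]$, supported in $[-1,1]$ and equal to $1$ near $0$. Write $\kappa(E)=\int e^{itE}\check\kappa(t)dt$ and set
\[
\Pi_\delta Y:=\int e^{ith/\delta}\,Y\,e^{-ith/\delta}\,\check\kappa(t)\,dt .
\]
The operator $\Pi_\delta Y$ is block tridiagonal with respect to spectral windows of length $\delta$. Proposition \ref{prop:eth} therefore gives
\begin{equation}\label{eq:pinch}
\lim_{\delta\to0}\|\Pi_\delta Y-\bar Y(h)\|=0\qquad\text{for all }Y\in\cA .
\end{equation}

\begin{lem}\label{lem:tensor}
Let $\omega$ be a state on $\cA\otimes_{\min}\cA^{\rm op}$ with $\omega((h\otimes1-1\otimes h)^2)=0$. Then $\omega(Y\otimes B)=\omega\big((\bar Y\bar B)(h)\otimes1\big)$ for all $Y,B\in\cA$.
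\end{lem}

\begin{proof}
Extend $\omega$ to $C^*(l_1,\dots,l_d)\otimes_{\min}\cA^{\rm op}$, and let $\psi$ be its GNS vector. Write $h'=1\otimes h$, so that $h\psi=h'\psi$. As $h'$ commutes with the $l_i$, we can substitute it for $E$ in \eqref{eq:fact} and \eqref{eq:bV}. There is now no error term: $\uu=\sum\bW_i(h')l_i\uu$.

Let $A(E,E')$ be a $2m\times2m$ matrix function that is smooth in the angles $\theta,\theta'\in[0,\pi]$, where $E=z(e^{i\theta})$ and $E'=z(e^{i\theta'})$. Define $A\#B$ by expanding $A$ in an absolutely convergent series of products, and letting $E$ and $E'$ act as $h'$ on the left and on the right of $B$. The number $\langle\uu,(A\#B)\uu\rangle$ does not change when $A$ is replaced by $\sum\bW_i(E)^*A\bW_i(E')$. This map is block triangular, and by Proposition \ref{prop:G}(4) it does not have the eigenvalue $1$ when $E\ne E'$. So $\langle\uu,(A\#B)\uu\rangle=0$ whenever $A$ vanishes near the diagonal.

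Take $A=(1-\kappa((E-E')/\delta))\,\bW_v(E)^*\mathbf J\bW_w(E')$. Since $l_w^*\uu=\bW_w(h')\uu$, we get $\omega(l_vl_w^*\otimes(B-\Pi_\delta B))=0$. By \eqref{eq:pinch},
\[
\omega(Y\otimes B)=\omega(Y\otimes\bar B(h))=\omega(Y\bar B(h)\otimes1).
\]
Finally $e^{ith}\psi=e^{ith'}\psi$, so $\omega(\cdot\otimes1)$ is invariant under $\Pi_\delta$, and \eqref{eq:pinch} applies again.
\end{proof}

\subsection{Excluding zero modes}
By \eqref{eq:schur}, \eqref{eq:D}, \eqref{eq:wick} and Stieltjes inversion, every $\phi\in L^1(\mu)$ satisfies
\begin{equation}\label{eq:coef}
\tau\big(U_w^*\,(\D^*\phi(h))_i\big)=-\int_I\phi(E)\,[\Tr W_{wi}](E)\,dE .
\end{equation}

\begin{lem}\label{lem:ker}
The map $\D^*$ is injective on $L^1(\tau)$.
\end{lem}

\begin{proof}
Let $\D^*B=0$. Then $hB-Bh=\sum_i\big(s_i(\D^*B)_i-(\D^*B)_is_i\big)=0$. So $\tau(BY)=\tau(B\,\Pi_\delta Y)$ for all $Y\in\cA$, and \eqref{eq:pinch} shows that $B=\phi(h)$ with $\phi\in L^1(\mu)$. Let $\mathcal W$ be the non-unital algebra generated by the functions $W_i$. By \eqref{eq:coef}, the functional $g\mapsto\int\phi\,[g]\,dE$ vanishes on $\Tr\mathcal W$.

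We use Razmyslov's trick. For $A_j,B_j\in\mathcal W$ and $n=m^2$, let
\[
g_0:=\sum_{\pi\in S_n}\operatorname{sgn}(\pi)\Tr\big(A_{\pi(1)}B_1\cdots A_{\pi(n)}B_n\big).
\]
By Burnside's theorem, the $A_j$ and $B_j$ can be given arbitrary values at one point of the circle. Choosing suitable matrix units makes $g_0\not\equiv0$. The function $g_0$ is an alternating form of top degree in the $A_j$. So for $A\in\mathcal W$, the product $m\Tr(A)g_0$ is the sum over $j$ of the same expression with $A_j$ replaced by $AA_j$. By iteration, $g_0\mathcal T\subset\Tr\mathcal W$.

The function $\cD(\zeta,\zeta)$ belongs to $\mathcal T$, because $\Tr\Phi_{\zeta,\zeta}^k=\sum_{|w|=k}\Tr W_w\Tr W_{\tilde w}$. It has simple zeros at $\pm1$. Together with Proposition \ref{prop:G}(3) and the simple zero of $\det G$ at $0$, this shows that the elements of $\mathcal T$ have no common critical point in the closed disc. Wermer's theorem \cite{We} states that a unital algebra of functions analytic near the closed disc, which separates its points and has no common critical point in it, is dense in the disc algebra.

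The function $\phi(z(\zeta))\,g_0(\zeta)\cD(\zeta,\zeta)z'(\zeta)$ is integrable on the circle. Its integral against $g\,d\zeta$ vanishes for all $g\in\mathcal T$, hence for all $g$ in the disc algebra. It therefore belongs to the Hardy space $H^1$. Choose a polynomial $q\ne0$ and an integer $k$ such that $\zeta^kq(z(\zeta))/(g_0\cD z')$ is analytic on the closed disc. Then the Fourier coefficients of $(q\phi)\circ z$ vanish below $-k$. By the symmetry $\zeta\mapsto1/\zeta$ they also vanish above $k$. Hence $\phi$ is a rational function.

Free semicircular variables satisfy no non-trivial rational identity \cite{MSY}. So $\D^*\phi(p)=0$ holds in the free skew field, and thus at every $t\in\R^d$ where it is defined. There it reads $\phi(p(t))\nabla p(t)=0$. As $p$ is not constant on $\R^d$, we conclude that $\phi=0$.
\end{proof}

\subsection{Computing the covariance}
Let $s'$ be a free copy of $s$. For a real smooth function $F$ put $\nabla F(s):=\D^*F'(h)$, and define
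\[
\sC(F_1,F_2):=\int_0^1\sum_i\tau\Big(\nabla F_1(s)_i\,\nabla F_2\big(ts+\sqrt{1-t^2}\,s'\big)_i\Big)dt .
\]
This will be the limiting covariance of $\Tr F_1(H)$ and $\Tr F_2(H)$. Let $c_w(F)=\int F'[\Tr W_w]\,dE$. By \eqref{eq:coef},
\[
\sC(F_1,F_2)=\sum_{|w|\ge1}|w|^{-1}c_w(F_1)\overline{c_w(F_2)} .
\]
By Lemma \ref{lem:ker}, $\sC(F,F)>0$ unless $F$ is constant on $I$. Now $\sum_{|w|=k}\Tr W_w(\zeta)\overline{\Tr W_w(\omega)}=\Tr\Phi_{\zeta,\bar\omega}^k$, and $\Phi_{\zeta,\bar\omega}$ has spectral radius at most $1$ on the torus. Insert a factor $r^{|w|}$ and let $r\uparrow1$, using $|1-r\nu|\ge\frac12|1-\nu|$ for $|\nu|\le1$ and dominated convergence. We obtain (compare \cite{DMB})
\begin{equation}\label{eq:cov}
\sC(F_1,F_2)=\frac1{2\pi^2}\iint_{I^2}F_1'(E)F_2'(E')\log\Big|\frac{\cD(\zeta,\omega)}{\cD(\zeta,\bar\omega)}\Big|\,dE\,dE',
\end{equation}
where $\zeta$ and $\omega$ are the points of the upper half circle with $z(\zeta)=E$ and $z(\omega)=E'$.

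For $j\ge1$, take the polynomial defined by $\varphi_j(2\cos\theta)=\frac2j\cos j\theta$, and cut it off smoothly in the region $j^{-2}\le|x|-2\le2j^{-2}$. Then
\[
\int\varphi_j'\varphi_k'\,d\msc=\delta_{jk},\qquad\|\varphi_j\|_{C^r(\R)}\le C_rj^{2r}.
\]
Define the infinite matrices
\[
\sC_{jk}:=\sC(\varphi_j\circ T_0^{-1},\varphi_k\circ T_0^{-1}),\qquad\sC_0:=\operatorname{diag}(1/j),\qquad\hat\sC:=\sC_0^{-1/2}\sC\,\sC_0^{-1/2}.
\]
For $p=\x_1$ one has $\cD=1-\zeta\omega$ and $\sC=\sC_0$. Call a matrix \emph{rapid} if its entries are $O((j+k)^{-r})$ for every $r$.

\begin{lem}\label{lem:cov}
The matrix $\hat\sC$ is positive and invertible on $\ell^2$, and $\hat\sC-1$, $\hat\sC^{-1}-1$ and $\log\hat\sC$ are rapid.
\end{lem}

\begin{proof}
In the angle variables, $T_0$ is an odd analytic diffeomorphism of the circle. By Proposition \ref{prop:G}(4), the kernel in \eqref{eq:cov}, pulled back by $T_0$, differs from the kernel for $p=\x_1$ by an analytic function on the torus that is odd in each angle. Up to a constant factor, the entries of $\sC-\sC_0$ are its sine coefficients. So $A:=\hat\sC-1$ is rapid.

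A null vector of $\hat\sC$ would decay rapidly, and would give a smooth non-constant $F$ with $\sC(F,F)=0$. Hence $\hat\sC$ is invertible. Finally, for $g$ smooth on $(0,\infty)$ we have $g(\hat\sC)=g(1)+g'(1)A+AA'A$ with $A'$ bounded, and $AA'A$ is rapid.
\end{proof}

\section{Inverting the differential of $p$}\label{sec:inv}

\subsection{Passing from $s$ to $X$}
Let $\fB_N:=\{\max_i\|X_i\|\le3\}$, and let $\|Y\|_\fB$ be the supremum of $\|Y(X)\|$ over all $N$ and all $X\in\fB_N$. The next lemma is a simple case of the polynomial method of \cite{CGTV}.

\begin{lem}\label{lem:poly}
\begin{enumerate}
\item Let $F$ be a linear combination of products of normalized traces of polynomials, of total degree at most $n$, with $|F|\le1$ on every $\fB_N$. Then $|\E F(X)-F(s)|\le Cn^6N^{-2}$ for $N\ge Cn^2$.
\item If $\|Y\|_\fB\le1$ and $\deg Y\le N^{1/100}$, then $\|Y(X)\|\le\|Y(s)\|+N^{-1/100}$ w.o.p., uniformly in $Y$.
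\item Let $Y$ be a product of fixed polynomials and of a fixed number of factors $F_l(q_l)$, where the $q_l$ are fixed self-adjoint polynomials and $\|F_l\|_{C^{15}(\R)}\le1$. Then $|\E\tr Y(X)-\tau(Y(s))|\le CN^{-2}$, and all moments of $N(\tr Y(X)-\tau(Y(s)))$ are bounded.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By Wick's formula, $\E F(X)=g(N^{-2})$ for a polynomial $g$ of degree at most $n$ with $g(0)=F(s)$. Outside $\fB_N$, Chebyshev's growth bound for $t\mapsto F(tX)$ gives $|F|\le(2\max\|X_i\|/3)^n$. This region contributes $O(e^{-cN})$ to the mean when $N\ge Cn$. So $|g(N^{-2})|\le2$ for all $N\ge N_0:=Cn^2$. These points form an $N_0^{-3}$-net of $[0,N_0^{-2}]$. On that interval Markov's inequality gives $\|g'\|_\infty\le2n^2N_0^2\|g\|_\infty$. Hence $\|g\|_\infty\le4$ and $\|g'\|_\infty\le Cn^6$.

(2) Let $t=N^{-1/100}$. By Jackson's theorem there is a polynomial $g$ of degree $O(t^{-3})$ with the following properties: $0\le g\le2$ on $[0,1]$; $g(u^2)\le N^{-2}$ for $0\le u\le\|Y(s)\|$; and $g(u^2)\ge1$ for $\|Y(s)\|+t/2\le u\le1$. Apply (1) to $\tr g(Y^*Y)$. It shows that $\|Y(X)\|\le\|Y(s)\|+t/2$ with probability $1-o(1)$. By Markov's inequality $Y$ is $Ct^{-2}$-Lipschitz on $\{\max\|X_i\|\le5/2\}$, so Gaussian concentration gives the claim.

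(3) On $\fB_N$, expand each $F_l$ in Chebyshev polynomials. The coefficients are $O(j^{-15})$. Use (1) for the terms of degree at most $N^{1/3}$ and the trivial bound for the others. The moment bounds follow from Gaussian concentration, since the gradient of $\tr Y$ is at most $CN^{-1/2}(1+\max\|X_i\|)^C$.
\end{proof}

For the unfolded eigenvalues $x_a=T_0^{-1}(\lambda_a)$, and also for $x\sim\GG$, we deduce that
\begin{equation}\label{eq:apriori}
\sup_N\E\|M_N\|_*^r<\infty\ \text{ for all }r,\qquad\max_a|x_a|\le2+CN^{-1/100}\ \text{ w.o.p.},
\end{equation}
where $\|M_N\|_*:=\sup\{|\int\phi\,dM_N|:\|\phi\|_{C^{20}(\R)}\le1\}$. For the first bound, expand $\phi$ in a Fourier series on an interval that contains all the $x_a$ when $X\in\fB_N$.

\subsection{Constructing a right inverse}

\begin{prop}\label{prop:inv}
Let $\eps=1/q$, where $q\ge4$ is an even integer. For large $N$ there are an open set $\mathcal U_N\subset\fB_N$ and a function $\Omega$ with values in $[0,1]$, compactly supported in $\mathcal U_N$ and invariant under unitary conjugation, such that $\PP(\Omega\ne1)\le Ce^{-cN}$. The function $\Omega^{1/4}$ is smooth, and its derivatives of each order are polynomially bounded in $N$. There are also $*$-preserving linear maps $\cV_X:M_N(\C)\to M_N(\C)^d$, smooth in $X\in\mathcal U_N$, such that $\D_X\cV_X=1$ and the following holds.
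\begin{enumerate}
\item For each $k\ge0$, the $k$-th derivative in $X$ satisfies
\[
\|\partial_{Z_1}\cdots\partial_{Z_k}\cV_XB\|\le C_kN^{(k+1)\eps}\|Z_1\|\cdots\|Z_k\|\,\|B\| .
\]
The same is true when the left side and any one of the arguments are measured in trace norm.
\item Define the Hermitian matrix $\xi(X)$ by
\begin{equation}\label{eq:xi}
\Tr(\xi B)=\sum_i\Tr\big(X_i(\cV_XB)_i\big)-N^{-1}\dv_X(\cV_XB).
\end{equation}
Let $I'\subset\R$ be an interval with $\mu(I')\ge N^{-1/300}$, and let $P=\mathbf 1_{I'}(H)$. Then w.o.p.
\[
\inf_{c\in\R}\|P(\xi-c)P\|\le N^{C\eps}\mu(I')^{1/2}.
\]
\end{enumerate}
\end{prop}

\begin{proof}
An element $a\otimes b$ of $\cP\otimes\cP^{\rm op}$ acts on matrices by $B\mapsto a(X)Bb(X)$. We write $\|\cdot\|_{r\to r}$ for the norm of an operator with respect to the normalized Schatten $r$-norm.

\emph{Step 1: an approximate inverse in the limit.}
We claim that there is $C_*\ge2$ with the following property. For every $\alpha>0$ there is $\cV^0\in(\cP\otimes\cP^{\rm op})^d$ such that
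\begin{equation}\label{eq:Psi}
\Psi:=1-\D\cV^0=\sum_\beta c_\beta\,a_\beta\otimes b_\beta,\qquad\sum_\beta|c_\beta|\le C_*,\qquad\|a_\beta\|_\fB,\|b_\beta\|_\fB\le1,
\end{equation}
and such that $\Psi$ has norm at most $\alpha$ in $\cA\otimes_{\min}\cA^{\rm op}$.

By density we may work in the completion of $\cP\otimes\cP^{\rm op}$ for the projective norm built from $\|\cdot\|_\fB$. This completion contains $\Pi=\Pi_\delta$, defined with $p$ in place of $h$, and the norm of $\Pi$ is bounded independently of $\delta$. We have $\D[(\x_iB-B\x_i)_i]=pB-Bp$, and $(1-\kappa(E/\delta))/E$ is the Fourier transform of an integrable function. So there is $\mathcal C$ with $\D\mathcal C=1-\Pi$.

Let $\gamma:=\Tr\rho\sigma$, extended from $I$ to a positive continuous function on $\R$. Put $A:=\D\D^*(\gamma(p)^{-1}\otimes1)$ and
\[
\cV^0:=\D^*(\gamma(p)^{-1}\otimes1)\Pi+\mathcal C(1+\Pi-A\Pi).
\]
Then $\Psi=\Pi(1-A)\Pi$, whose projective norm is bounded independently of $\delta$. By \eqref{eq:D} and \eqref{eq:frho}, every state as in Lemma \ref{lem:tensor} vanishes on $1-A$. Since $\|(h\otimes1-1\otimes h)\Pi\|_{\min}\le\delta$, weak compactness of the set of states shows that the numerical radius of $\Psi$ tends to $0$ with $\delta$. This proves the claim.

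\emph{Step 2: the large singular vectors of $\Psi_X$.}
Let $\mathsf P_n$ be the orthogonal projection of $M_N(\C)$ onto the span of the words in $X$ of length at most $n$. We show that for some $n$ and all large $N$,
\begin{equation}\label{eq:AO}
\PP\big(\|\Psi_X(1-\mathsf P_n)\|_{2\to2}\le3\alpha\big)\ge3/4 .
\end{equation}
(This statement is related to the random Akemann--Ostrand property conjectured in \cite{HJK}.)

Let $\mathcal N$ be the number of eigenvalues of $\Psi_X^*\Psi_X$ above $2\alpha^2$. The normalized trace of the operator $a\otimes b$ on $M_N(\C)$ is $\tr a\,\tr b$. Take a smooth function that vanishes on $[0,\alpha^2]$ and equals $1$ beyond $2\alpha^2$, and apply Lemma \ref{lem:poly}(1) to its Chebyshev expansion, as in the proof of Lemma \ref{lem:poly}(3). This gives $\E[\mathcal N;\fB_N]\le C$.

Let $g$ be the piecewise linear function that equals $0$ below $2\alpha^2$ and $1$ above $3\alpha^2$. Let $\mathsf K_X$ be $g(\Psi_X^*\Psi_X)$ multiplied by a Lipschitz cutoff in $\max\|X_i\|$, equal to $1$ below $5/2$ and to $0$ above $3$. Then $\E\|\mathsf K\|_{HS}^2\le C$, where the Hilbert--Schmidt norm is that of operators on $M_N(\C)$.

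Let $\partial_e$ run over the derivatives in an orthonormal basis of tuples of Hermitian matrices. For a unit vector $B\in M_N(\C)$ and $X\in\fB_N$ we have $\sum_e\|\partial_e(\Psi^*\Psi)B\|^2_{HS}\le CN$. This follows from $\sum_e\|aeb\|^2_{HS}=\|a\|_{HS}^2\|b\|_{HS}^2$, valid for an orthonormal basis of Hermitian matrices. A divided difference of $g$ vanishes unless one of its arguments exceeds $2\alpha^2$. Therefore
\[
N^{-1}\E\sum_e\|\partial_e\mathsf K\|_{HS}^2\le C\,\E[\mathcal N;\fB_N]\le C .
\]
The left side is the Ornstein--Uhlenbeck energy of $\mathsf K$. So the part $\mathsf K_n$ of $\mathsf K$ of Hermite degree at most $n$ satisfies $\E\|\mathsf K-\mathsf K_n\|^2_{HS}\le C/n$.

The map $X\mapsto\mathsf K_n$ is polynomial and unitarily equivariant. By the first fundamental theorem of invariant theory \cite{Pr}, at each $X$ it is a linear combination of the operators
\[
B\mapsto N^{-1}vBw,\qquad B\mapsto v\tr(wB),
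\]
where $v,w$ are words in $X$ of length at most $n$. The Hilbert--Schmidt Gram matrix of this finite family converges in probability to a positive definite matrix. Indeed, within each of the two groups the entries are $\tr(v^*v')\tr(w^*w')$, and the mixed entries are $O(1/N)$. So with probability $1-o(1)$ all coefficients are at most $C_n\|\mathsf K_n\|_{HS}$.

The operators of the second kind vanish on the range of $1-\mathsf P_n$, and those of the first kind have norm $O(1/N)$. Hence $\|\mathsf K_n(1-\mathsf P_n)\|_{2\to2}\to0$ in probability. When $\max\|X_i\|\le5/2$ we have $\|\Psi(1-\mathsf K)\|_{2\to2}\le2\alpha$. So \eqref{eq:AO} follows by taking $n$ large.

\emph{Step 3: from Hilbert--Schmidt to Schatten norms.}
For $r<1$ and $n'\ge n$ let
\[
\Theta_XB:=\sum_{|w|\le n'}r^{|w|}U_w(X)\tr(U_w(X)^*B).
\]
Choose $r$ with $C_*(1-r^n)<\alpha$, and then $n'$ with $\sum_{k>n'}(k+1)r^k\le\frac12$. We claim that $\|\Theta_X\|_{\infty\to\infty}\le2$ with probability $1-o(1)$.

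Indeed, take matrices $X$ converging strongly to $s$, and any contractions $B_N$. Along a subsequence, $\tr(U_w^*B_N)\to\tau(U_w^*B)$ for all $w$, where $B$ is a contraction in the von Neumann algebra of $s$. So $\|\Theta_XB_N\|\to\|\Theta_sB\|$. The map $U_w\mapsto r^{|w|}U_w$ is unital and completely positive, and an element of Wick degree $k$ has norm at most $k+1$ times its $L^2$ norm \cite{Bo}. Thus $\|\Theta_sB\|\le3/2$, which proves the claim.

Since $\Theta_X$ is self-adjoint, the same bound holds for $\|\Theta_X\|_{1\to1}$. So with probability at least $2/3$, the operator $\Psi(1-\Theta)$ has norm at most $3C_*$ for the exponents $1$ and $\infty$, and at most $7\alpha$ for the exponent $2$. By Riesz--Thorin interpolation, its norms for the exponents $q$ and $q'=q/(q-1)$ are at most $3C_*(7\alpha)^{2/q}$. We fix $\alpha$ so that this is at most $C_*^{-q}/4$.

By Lemma \ref{lem:ker} and duality, $\D[\cP^d]$ is dense in $L^q(\tau)$. For $|w|\le n'$ choose $Z_w\in\cP^d$ with $\D[Z_w]$ close to $r^{|w|}\Psi U_w$ in $L^q(\tau)$. Put
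\[
\cV^1:=\cV^0+\sum_{|w|\le n'}Z_w\tr(U_w^*\,\cdot),\qquad\mathcal R:=1-\D\cV^1 .
\]
Then $\mathcal R=\Psi(1-\Theta)+\sum_w(r^{|w|}\Psi U_w-\D[Z_w])\tr(U_w^*\,\cdot)$. If the approximations are good enough, the invariant set on which
\[
\max_i\|X_i\|\le5/2,\qquad\|\mathcal R\|_{q\to q}\le C_*^{-q}/2,\qquad\|\mathcal R\|_{q'\to q'}\le C_*^{-q}/2
\]
has probability at least $1/2$.

These norms are Lipschitz functions on $\fB_N$, with constants independent of $N$. So both norms of $\mathcal R$ are at most $C_*^{-q}$ on a neighborhood $\mathcal U_N\subset\fB_N$ of this set, of fixed radius $r_0$ in the unnormalized Hilbert--Schmidt norm. By Gaussian isoperimetry, the neighborhood of radius $r_0/4$ has probability at least $1-e^{-cN}$. We obtain $\Omega^{1/4}$ by mollifying, at scale $N^{-2}$ in each coordinate, the indicator of the neighborhood of radius $r_0/2$, and averaging over the unitary group.

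Set $\cV:=\cV^1(1-\mathcal R)^{-1}$, so that $\D\cV=1$. The norms of $(1-\mathcal R)^{-1}$ for the exponents $1$ and $\infty$ are at most $2N^\eps$. A derivative of order $k$ contains at most $k+1$ such factors, so (1) follows from H\"older's inequality. At the end we replace $\cV B$ by $\frac12(\cV B+(\cV B^*)^*)$. This preserves (1) and replaces $\xi$ by its Hermitian part.

\emph{Step 4: the matrix $\xi$.}
If $X'$ is an independent copy of $X$, then
\begin{equation}\label{eq:div}
N^{-1}\dv_X(\cV B)=\E_{X'}\sum_i\Tr\big(X_i'\,(\partial_{X'}\cV B)_i\big).
\end{equation}
Let $j_0=\lceil\eps\log N/\log C_*\rceil$, so that $C_*^{j_0}\le C_*N^\eps$ and $C_*^{-qj_0}\le1/N$. Expand $\cV=\sum_j\cV^1\mathcal R^j$. By \eqref{eq:div}, the terms with $j\ge j_0$ contribute $O(N^{-1+C\eps})$ to $\xi$.

For $j<j_0$, write $\mathcal R^j=\Psi^j+\sum_{l<j}\mathcal R^{j-1-l}(\mathcal R-\Psi)\Psi^l$. This shows that $\cV^1\mathcal R^j$ is the sum of $\cV^0\Psi^j$ and of $O(j_0)$ operators $B\mapsto Z(X)\tr(Y(X)B)$. Here $Z$ and its differential have norm at most $N^{C\eps}$, and $Y$ is the polynomial defined by $\tr(YB)=\tr(U_w^*\Psi^lB)$ for some $l\le j$. Such an operator contributes to $\xi$ the matrix
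\[
\Big(\sum_i\tr X_iZ_i-N^{-2}\dv Z\Big)Y-N^{-2}\partial_ZY ,
\]
in which the scalar factor is $O(N^{C\eps})$.

A term $B\mapsto aBb$ in the $i$-th component of $\cV^0\Psi^j$ contributes $bX_ia$, minus $\tr(a')ba''$ for each way of writing a monomial of $a$ as $a'\x_ia''$, minus $\tr(b'')b'a$ for each way of writing a monomial of $b$ as $b'\x_ib''$. Now expand the powers of $\Psi$ by \eqref{eq:Psi} and use Leibniz's rule. We get
\[
\xi=\sum_\beta t_\beta(X)\,Y_\beta(X)+O(N^{-1+C\eps}),\qquad\sum_\beta|t_\beta(X)|\le N^{C\eps},
\]
where the $Y_\beta$ form a deterministic family of $N^{O(1)}$ polynomials of degree $O(\log N)$ with $\|Y_\beta\|_\fB\le1$.

Take a smooth cutoff equal to $1$ on $I'$ and supported within distance $|I'\cap I|$ of $I'$. Approximate it on $[-\|p\|_\fB,\|p\|_\fB]$, up to $N^{-1}$, by a polynomial $\chi$ of degree $N^{1/250}$. Apply Lemma \ref{lem:poly}(2) and Proposition \ref{prop:eth} to $\chi(p)(Y_\beta-\bar Y_\beta(E))\chi(p)$, with $E\in I'\cap I$. We find that w.o.p., for all $\beta$,
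\[
\|P(Y_\beta(X)-\bar Y_\beta(E))P\|\le C(\log N)^3\mu(I')^{1/2}+CN^{-1/100}.
\]
Summing over $\beta$ proves (2).
\end{proof}

\section{Controlling the force on an eigenvalue}\label{sec:force}

Fix a small $\eta>0$, and apply Proposition \ref{prop:inv} with $\eps$ much smaller than $\eta$. Let $\hat\PP$ be the probability measure proportional to $\Omega\,d\PP$. It is exponentially close to $\PP$. As $p$ is a submersion on $\mathcal U_N$, the matrix $H$ has under $\hat\PP$ a smooth, compactly supported, unitarily invariant density $\varrho$. Its eigenvalues have density proportional to $\varrho(\lambda)\prod_{a<b}(\lambda_b-\lambda_a)^2$. We define the forces
\[
\fo_a:=-N^{-1}\partial_{\lambda_a}\log\varrho .
\]

\subsection{Differentiating along cycles}
Let $F$ be smooth and compactly supported in $\mathcal U_N$, and let $\varrho_F$ be the density of $p_\#(F\,d\PP)$. As in Malliavin calculus, $\D\cV=1$ and Gaussian integration by parts give
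\begin{equation}\label{eq:ibp}
\partial_B\varrho_F=\varrho_{F'},\qquad F':=\partial_{\cV B}F-N\Tr(\xi B)F .
\end{equation}
Taking $F=\Omega$, we see that $\max_a|\fo_a|\le N$ w.o.p., and that $\hat\E|\fo_a|^4$ is polynomially bounded. Iterating \eqref{eq:ibp},
\begin{equation}\label{eq:high}
\frac{\partial_{B_0}\cdots\partial_{B_k}\varrho}{\varrho}(H)=\sum_\pi\hat\E\Big[\prod_{\beta\in\pi}\big(-N\Lambda_\beta((B_i)_{i\in\beta})\big)\,\Big|\,H\Big]+\text{error}.
\end{equation}
The sum is over the partitions $\pi$ of $\{0,\dots,k\}$. The form $\Lambda_\beta$ is obtained by differentiating one of the $\Tr(\xi B_i)$ along the fields $\cV B_j$ for the other indices of the block $\beta$. The error collects the terms in which $\Omega$ is differentiated. Its norm as a multilinear form has exponentially small mean. By Proposition \ref{prop:inv}(1) and \eqref{eq:div}, for each $i\in\beta$,
\begin{equation}\label{eq:Lambda}
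|\Lambda_\beta|\le C_kN^{C\eps|\beta|}\Tr|B_i|\prod_{j\in\beta\setminus\{i\}}\|B_j\| .
\end{equation}
Formula \eqref{eq:high} is an identity between multilinear forms. So we may use complex directions $B_i$ that depend on $H$.

Let $e_{ab}$ be the matrix units in an eigenbasis of $H$. For distinct indices $a_0,\dots,a_k$ with $k\ge1$,
\begin{equation}\label{eq:cycle}
\partial_{e_{a_0a_1}}\partial_{e_{a_1a_2}}\cdots\partial_{e_{a_ka_0}}\varrho=\sum_{i=0}^k\frac{\partial_{\lambda_{a_i}}\varrho}{\prod_{j\ne i}(\lambda_{a_i}-\lambda_{a_j})}.
\end{equation}
Indeed, adding $\sum t_ie_{a_ia_{i+1}}$ to $H$, with $a_{k+1}=a_0$, changes the factor $\prod_i(z-\lambda_{a_i})$ of its characteristic polynomial into $\prod_i(z-\lambda_{a_i})-t_0\cdots t_k$. This proves \eqref{eq:cycle} for invariant polynomials, and the general case follows by approximation.

\begin{prop}\label{prop:smooth}
W.o.p.\ under $\hat\PP$ there is a function $g$, depending on $\lambda$, such that $\|g^{(r)}\|_\infty\le C_rN^{1+r\eta}$ for all $r$ and $\max_a|\fo_a-g(\lambda_a)|\le N^{-3}$.
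\end{prop}

\begin{proof}
Cut $I$ into intervals of equal $\mu$-mass $\fm\asymp N^{-\eta}$, which we call cells. Neighboring cells have comparable lengths, between $c\fm$ and $C\fm^{2/3}$. By \eqref{eq:apriori}, w.o.p.\ each cell contains at least $n:=\lfloor N\fm/2\rfloor$ eigenvalues. Let $I_0$ be the union of a cell and its neighbors. For an extreme cell, extend $I_0$ beyond the edge by the length of that cell. W.o.p.\ these sets cover the spectrum.

Fix a large integer $k$. Choose $k$ pairwise non-adjacent cells outside $I_0$, as close to it as possible. In the $i$-th one choose a set $S_i$ of $n$ indices of eigenvalues. All these cells and $I_0$ lie in an interval $I'$ with $\mu(I')\le C_k\fm$ and $|I'|\le C_k\fm^{2/3}$.

Let $g_0$ be the average, over $(a_1,\dots,a_k)\in\prod S_i$, of the polynomial of degree less than $k$ that takes the value $\fo_{a_i}$ at $\lambda_{a_i}$. On $I_0$ we have $|g_0^{(r)}|\le C_kN\fm^{-r}$. Let $\lambda_a\in I_0$, and put $a_0=a_{k+1}=a$. By Newton's remainder formula and \eqref{eq:cycle},
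\begin{equation}\label{eq:newton}
\fo_a-g_0(\lambda_a)=-\frac1{Nn^k}\sum_{a_i\in S_i}\ \prod_{i=1}^k(\lambda_a-\lambda_{a_i})\ \frac{\partial_{e_{a_0a_1}}\cdots\partial_{e_{a_ka_0}}\varrho}{\varrho}.
\end{equation}

We represent this sum as a Gaussian average. For $1\le i\le k$ let $A_i$ be independent $N\times n$ matrices, whose rows in $S_i$ have independent complex Gaussian entries of variance $1/n$ and whose other rows are zero. Their norms have bounded moments. Let $A_0=A_{k+1}$ have a single non-zero entry, equal to $1$, in position $(a,1)$. Set
\[
B_0=A_0A_1^*,\qquad B_i=(\lambda_a-H)A_iA_{i+1}^*\quad(1\le i\le k).
\]
By Wick's formula, the right side of \eqref{eq:newton} is $-N^{-1}\E_A\,\partial_{B_0}\cdots\partial_{B_k}\varrho/\varrho$. We insert \eqref{eq:high} and, for fixed $X$, estimate the average of the term given by a partition $\pi$. Say that $\pi$ has $r$ blocks, of which $r_1$ are singletons.

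Each $A_i$ with $1\le i\le k$ occurs twice: linearly in the block of $i$, and antilinearly in the block of $i-1$. Regard it as an edge between these blocks. The resulting graph is connected; choose a spanning tree. Keep the matrices outside the tree fixed, and integrate the others one at a time, starting from the leaves. At a leaf, the form is $\Tr(Z^*A_i)$ or its conjugate. By the trace norm bound \eqref{eq:Lambda}, $\|Z\|$ is at most the constant of that form times the operator norms of its other arguments. Integration over $A_i$ replaces $A_i$ in the neighboring block by $Z/n$, restricted to the rows $S_i$. So each tree edge gives a factor $1/n$. At the last block, we bound the trace norm by $n$ times the operator norm.

Each factor $\lambda_a-H$ costs at most $|I'|$. A singleton $\Tr(\xi B_i)$ involves only a block of $\xi$ between two disjoint sets of eigenvectors with eigenvalues in $I'$. By Proposition \ref{prop:inv}(2), w.o.p.\ its constant is $C_kN^{C\eps}\fm^{1/2}$. Altogether the term is at most
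\[
C_kN^{C\eps k}\,N^rn^{2-r}\,\fm^{2k/3}\,\fm^{r_1/2}\le C_kN^{2+C\eps k}\,\fm^{2k/3-(k+1)/2},
\]
where we used $2r-r_1\le k+1$. Off the event of Proposition \ref{prop:inv}(2) the term is polynomially bounded, and w.o.p.\ the conditional probability of this given $H$ is less than any power of $N$.

Thus $|\fo_a-g_0(\lambda_a)|\le C_kN^{2-k(\eta/6-C\eps)}$, up to the negligible error terms. This is at most $N^{-3}$ if $C\eps<\eta/12$ and $k$ is large. To obtain $g$, glue the polynomials $g_0$ with a partition of unity.
\end{proof}

\subsection{Reducing to few modes}
Let $\mathsf h$ be the density, with respect to $\GG$, of $x=(T_0^{-1}(\lambda_a))_a$ under $\hat\PP$. Cut $[-2,2]$ into $N$ intervals of equal $\msc$-mass, and let $\bar x_a$ be the barycenter of the $a$-th one. Put
\[
K:=\lfloor N^{2\eta}\rfloor,\qquad v_j:=(\varphi_j'(\bar x_a))_{a\le N},\qquad Y_j:=\int\varphi_j\,dM_N .
\]
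We write $\psi[x,y]$ for the divided difference of a function $\psi$. The divergence with respect to $\GG$ of the field $(\psi(x_a))_a$ is
\begin{equation}\label{eq:divG}
-N\int\Xi\psi\,dM_N+\iint\psi[x,y]\,dM_N(x)\,dM_N(y),\qquad\Xi\psi(x):=x\psi(x)-2\int\psi[x,y]\,d\msc(y).
\end{equation}
Here $\Xi$ is the operator of \cite{BFG} for the Gaussian potential. For $|x|\le2+j^{-2}$ one has $\Xi\varphi_j'=j\varphi_j$, up to an additive constant.

\begin{cor}\label{cor:modes}
There is a decomposition $\nabla\log\mathsf h=\sum_{j\le K}c_jv_j+\mathbf r$ with
\[
\hat\E|c|^2\le N^{C\eta},\qquad\hat\E|\mathbf r|^2\le N^{-1+C\eta}.
\]
Moreover, for $j\le K$, the mean of $|Y_j-v_j\cdot(x-\bar x)|$ is at most $N^{-1+C\eta}$ under both $\hat\PP$ and $\GG$.
\end{cor}

\begin{proof}
The change of variables gives
\[
\partial_a\log\mathsf h=-NT_0'(x_a)\fo_a+Nx_a+2\sum_b(\partial_1\log T_0[\cdot,\cdot])(x_a,x_b).
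\]
By Proposition \ref{prop:smooth}, w.o.p.\ this equals $\tilde g(x_a)+O(N^{-2})$, where $|\tilde g^{(r)}|\le C_rN^{2+r\eta}$ on $[-3,3]$. Truncate the expansion of $\tilde g$ in the basis $(\varphi_j')$ at $j=K$. The error is smaller than any power of $N$ in every $C^r([-2,2])$. By Taylor's formula at $\pm2$, it is equally small within distance $CN^{-1/100}$ of $[-2,2]$, since $\eta$ is small. So w.o.p.
\begin{equation}\label{eq:cj}
\partial_a\log\mathsf h=\sum_{j\le K}c_j\varphi_j'(x_a)+O(N^{-2}).
\end{equation}
On the exceptional events of this proof we set $c=0$. They are negligible, because $\hat\E|\nabla\log\mathsf h|^4$ is polynomially bounded.

By \eqref{eq:apriori}, the matrix $\big(N^{-1}\sum_a\varphi_j'\varphi_k'(x_a)\big)_{j,k\le K}$ is w.o.p.\ close to the identity. To bound $c$, it therefore suffices to show that, for $\psi=\varphi_j'$,
\[
\hat\E\Big(\sum_a\psi(x_a)\partial_a\log\mathsf h\Big)^2\le N^{2+C\eta}.
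\]
The sum is the difference of the divergences of $(\psi(x_a))_a$ with respect to $\mathsf h\,\GG$ and to $\GG$. The second one is controlled by \eqref{eq:divG} and \eqref{eq:apriori}.

For the first one, let $\tilde\psi=(T_0'\psi)\circ T_0^{-1}$. The field $Z=\cV_X\tilde\psi(H)$ moves each $x_a$ with speed $\psi(x_a)$. So this divergence is $\hat\E[\Omega^{-1}\dv_\PP(\Omega Z)\,|\,x]$, where $\dv_\PP$ is the Gaussian divergence. Apply the standard inequality $\E(\dv_\PP Z')^2\le N\E|Z'|^2+\E\|\nabla Z'\|_{HS}^2$ to $Z'=\Omega^{1/2}Z$. By Proposition \ref{prop:inv}(1) and interpolation, $|Z|^2\le N^{1+C\eta}$, and $\nabla Z$ has norm at most $N^{C\eta}$ on a Euclidean space of dimension $dN^2$. The terms containing $\nabla\Omega^{1/2}$ are exponentially small. This proves $\hat\E|c|^2\le N^{C\eta}$.

It follows that $\hat\E|\nabla\log\mathsf h|^2\le N^{1+C\eta}$. The measure $\GG$ lives on a convex set, and its Hamiltonian has Hessian at least $N$. The logarithmic Sobolev and Talagrand inequalities \cite{BL} give a coupling of $x$ with $x'\sim\GG$ such that $\E|x-x'|^2\le N^{-1+C\eta}$.

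Let $\mathsf w$ be $N$ times the squared quadratic Wasserstein distance between $N^{-1}\sum\delta_{x_a}$ and $\msc$. Under $\GG$ its mean is $O(N^{-1}\log N)$ \cite{Da}. So under $\hat\PP$ its mean is at most $N^{-1+C\eta}$. Since $\sqrt{\mathsf w}$ is a $C$-Lipschitz function of $X$, we also have $\mathsf w\le N^{-1+C\eta}$ w.o.p. Now $|x-\bar x|^2\le\mathsf w$, so we may replace $x_a$ by $\bar x_a$ in \eqref{eq:cj} with the stated error. Finally, Taylor's formula gives $|Y_j-v_j\cdot(x-\bar x)|\le\|\varphi_j''\|_\infty\mathsf w$.
\end{proof}

\section{Building the transport map}\label{sec:flow}

By Lemma \ref{lem:cov}, the matrices $\sB:=\frac12\sC_0^{1/2}(\log\hat\sC)\sC_0^{-1/2}$ and $\mathsf A:=\sC_0^{-1/2}(\hat\sC^{-1}-1)\sC_0^{-1/2}$ are rapid. We set
\begin{equation}\label{eq:zk}
\mathbf z(x,y):=\sum_{j,k}\sB_{jk}\varphi_j'(x)\varphi_k(y),\qquad\mathbf k(x,y):=\sum_{j,k}\mathsf A_{jk}\varphi_j(x)\varphi_k(y),\qquad c_0:=-\Tr\sB .
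\end{equation}
With $Y=(Y_j)_{j\ge1}$, let
\[
\mathsf q(x):=e^{c_0-\frac12Y\cdot\mathsf AY},\qquad\mathcal E_N:=\{\|M_N\|_*\le N^\eta,\ \max_a|x_a|\le2+N^{-1/200}\}.
\]
By \eqref{eq:apriori}, $\mathcal E_N$ holds w.o.p.\ under both laws. We shall compare each of $(F_1^N)_\#\GG$ and $\mathsf h\,\GG$ with $\mathsf q\,\GG$.

\subsection{Following the flow}

\begin{lem}\label{lem:flow}
On $\mathcal E_N$, the density of $(F_1^N)_\#\GG$ with respect to $\GG$ is $\mathsf q\,(1+O(N^{-1+C\eta}))$.
\end{lem}

\begin{proof}
The vector field is $N^{-1}\psi(x_a)$, with $\psi=\sum_j(\sB Y)_j\varphi_j'$. Its flow is a diffeomorphism that preserves the order of the coordinates. Since $\|\psi\|_{C^r}\le C_r\|M_N\|_*$, Gronwall's lemma shows that $\|M_N\|_*$ changes by at most a constant factor in unit time. So along a trajectory that ends in $\mathcal E_N$ we have $\|M_N\|_*\le CN^\eta$ and $\max|x_a|\le2+2N^{-1/200}$.

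Along it, $\dot Y_j=(\sB Y)_j+N^{-1}\int\varphi_j'\psi\,dM_N$. Hence
\[
Y_j(t)=\big(e^{(t-1)\sB}Y(1)\big)_j+O(j^CN^{-1+C\eta}).
\]
The divergence of the field with respect to $\GG$ is $N^{-1}$ times \eqref{eq:divG}, plus the term $N^{-1}\sum_{a,j,k}\sB_{jk}\varphi_j'\varphi_k'(x_a)$ that comes from the dependence of $\psi$ on $x$. The indices $j>N^{1/500}$ are negligible, and for the others $\int\Xi\varphi_j'\,dM_N=jY_j$. So the divergence is
\[
\Tr\sB-Y\cdot\sC_0^{-1}\sB Y+O(N^{-1+C\eta}).
\]
The logarithm of the density is minus the integral of this quantity over $t\in[0,1]$. It remains to note that
\[
\int_0^1e^{(t-1)\sB^{\mathsf T}}\sC_0^{-1}\sB\,e^{(t-1)\sB}dt=\tfrac12\,\sC_0^{-1/2}\Big(\int_0^1\hat\sC^{\,t-1}\log\hat\sC\,dt\Big)\sC_0^{-1/2}=-\tfrac12\mathsf A .\qedhere
\]
\end{proof}

\subsection{Conditioning on the low modes}
Let $\varsigma:=N^{-1/10}$, let $\mathbf g$ be an independent standard Gaussian vector in $\R^K$, and set
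\[
y:=\big(v_j\cdot(x-\bar x)\big)_{j\le K}+\varsigma\,\mathbf g .
\]
Let $\mathbf P$ and $\mathbf G$ be the laws of $(x,y)$ when $x$ has law $\mathsf h\,\GG$ and $\GG$, respectively. Conditioning on $y$ adds convexity in the directions $v_j$, much as in the convexification argument of \cite{BEY}. Denote by $\mathsf N$ and $\mathsf N_0$ the centered Gaussian laws on $\R^K$ whose covariances are the $K\times K$ corners of $\sC+\varsigma^2$ and $\sC_0+\varsigma^2$.

\begin{lem}\label{lem:cond}
If $\eta$ is small enough, then $\|\mathbf P-\mathbf P(dy)\mathbf G(dx|y)\|_{TV}\le N^{-1/20}$. Moreover, $\|\mathbf P(dy)-\mathsf N\|_{TV}$ and $\|\mathbf G(dy)-\mathsf N_0\|_{TV}$ are at most $N^{-1/2}$.
\end{lem}

\begin{proof}
The Hamiltonian of $\mathbf G(dx|y)$ has Hessian at least $\mathsf H:=N+\varsigma^{-2}\sum_jv_jv_j^{\mathsf T}$. The measure $\mathbf P(dx|y)$ is proportional to $\mathsf h\,\mathbf G(dx|y)$. By the logarithmic Sobolev inequality and Corollary \ref{cor:modes}, the mean of their relative entropy is at most
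\[
\tfrac12\hat\E\big[\nabla\log\mathsf h\cdot\mathsf H^{-1}\nabla\log\mathsf h\big]\le\varsigma^2\hat\E|c|^2+N^{-1}\hat\E|\mathbf r|^2\le N^{-1/5+C\eta}.
\]
Pinsker's inequality gives the first claim.

For the second we may work under $\PP$. Regard $Y_j$ as a function of $X$. Let $X'$ be an independent copy of $X$, and put
\[
\mathsf S_{jk}:=N^{-1}\int_0^1\nabla Y_k(X)\cdot\nabla Y_j\big(tX+\sqrt{1-t^2}X'\big)\,dt .
\]
Gaussian integration by parts gives $\E[(Y_j-\E Y_j)\phi(Y)]=\sum_k\E[\mathsf S_{jk}\partial_k\phi(Y)]$ for smooth $\phi$ on $\R^K$. Apply Lemma \ref{lem:poly}(3), with $2d$ matrices. For $j,k\le K$ it shows that $|\E Y_j|$ and $\E|\mathsf S_{jk}-\sC_{jk}|$ are at most $N^{-1+C\eta}$.

By the usual Gaussian interpolation \cite[Chapter 6]{NP}, $\E\phi(Y)$ differs from its Gaussian counterpart by at most $N^{-1+C\eta}\|\phi\|_{C^2}$. By Corollary \ref{cor:modes} the same holds with $v_j\cdot(x-\bar x)$ in place of $Y_j$. Now take $\phi=\E\chi(\cdot+\varsigma\mathbf g)$ with $|\chi|\le1$. Its partial derivatives of order at most two are $O(\varsigma^{-2})$, which gives the bound for $\mathbf P(dy)$. The bound for $\mathbf G(dy)$ is the case $p=\x_1$.
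\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:T}]
Let $\mathsf q_K:=d\mathsf N/d\mathsf N_0$. By Lemma \ref{lem:cov}, under $\mathsf N$ the function $\log\mathsf q_K$ is a bounded constant plus a quadratic form in standard Gaussian variables whose trace norm is bounded independently of $N$. So $\mathsf N(\mathsf q_K>N^{1/4})\le CN^{-c}$. Lemma \ref{lem:cond} then gives
\[
\big\|\mathbf P-\mathbf 1_{\{\mathsf q_K(y)\le N^{1/4}\}}\,\mathsf q_K(y)\,\mathbf G\big\|_{TV}\le CN^{-c}.
\]

Let $\mathcal E'$ be the event that $x\in\mathcal E_N$, that $\mathsf q_K(y)\le N^{1/4}$, and that $|y_j-Y_j|\le\varsigma N^\eta$ for all $j\le K$. By Corollary \ref{cor:modes}, $\mathbf P(\mathcal E')\ge1-CN^{-c}$. On $\mathcal E'$,
\[
|\log\mathsf q_K(y)-\log\mathsf q(x)|\le\varsigma N^{C\eta}.
\]
Indeed, the corners of $\sC$ and $\sC_0$ have inverses of norm $O(K)$, so removing $\varsigma^2$ from the covariances and replacing $y$ by $Y$ costs at most $\varsigma N^{C\eta}$. The modes $j>K$ contribute less than any power of $N$, because $\hat\sC-1$ is rapid and $|Y_j|\le Cj^{40}N^\eta$. Consequently
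\begin{equation}\label{eq:last}
\|\mathbf P-\mathbf 1_{\mathcal E'}\,\mathsf q(x)\,\mathbf G\|_{TV}\le CN^{-c}.
\end{equation}

Let $\nu$ be the $x$-marginal of $\mathbf 1_{\mathcal E'}\mathsf q\,\mathbf G$. By Lemma \ref{lem:flow},
\[
\nu\le\mathbf 1_{\mathcal E_N}\mathsf q\,\GG\le(1+CN^{-c})\,(F_1^N)_\#\GG .
\]
By \eqref{eq:last}, $\nu$ is within $CN^{-c}$ of the probability measure $\mathsf h\,\GG$. Comparing total masses, we see that $\nu$, $\mathbf 1_{\mathcal E_N}\mathsf q\,\GG$, $(F_1^N)_\#\GG$ and $\mathsf h\,\GG$ are all within $CN^{-c}$ of one another. Since $\hat\PP$ is exponentially close to $\PP$, both estimates of the theorem follow. Mutual contiguity holds because, by \eqref{eq:apriori}, $\log\mathsf q$ is tight under both laws.
\end{proof}

\section{From transport to universality}\label{sec:univ}

\begin{proof}[Proof of Theorem \ref{thm:univ}]
By Theorem \ref{thm:T}(1) there is a coupling in which $\lambda=T^N(x)$ with probability at least $1-CN^{-c}$. Let $M_N^t$ be the measure $M_N$ of the configuration $F^N_t(x)$. Let $\Theta_t$ be the flow on $\R$ of the time-dependent field $N^{-1}\int\mathbf z(\cdot,y)\,dM_N^t(y)$. Then $F_t^N(x)_a=\Theta_t(x_a)$ for every $a$.

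As in Lemma \ref{lem:flow}, the $C^k$ norm of this field is at most $C_k\|M_N^0\|_*/N$. This is bounded, since $\|M_N^0\|_*\le2N$. Gronwall's lemma gives
\[
\|\Theta_1-\mathrm{id}\|_{C^k}\le C_k\|M_N^0\|_*/N .
\]
By \eqref{eq:apriori}, the function $T_1^N:=N(T_0\circ\Theta_1-T_0)$ has the required properties.

The ratio in (1) is a value of $\Theta_1'$, which proves (1). For (2), Taylor's formula at $2$ gives
\[
N^{2/3}(\lambda_{N+1-j}-E_+)=T_0'(2)\,N^{2/3}(x_{N+1-j}-2)+o(1)
\]
in probability. So (2) reduces to the classical result for the GUE \cite{AGZ}. Finally, the supremum in (3) equals $\sup_t|M_N((-\infty,t])|$, computed for the unfolded eigenvalues. Under $\GG$ its ratio to $\log N$ tends to $1/\pi$ in probability \cite{CFLW}. Convergence in probability to a constant is preserved by the contiguity in Theorem \ref{thm:T}(2).
\end{proof}

\end{document}
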